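\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\hq}{/\!\!/}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\map}{\mathrm{map}}
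\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cre}{\mathrm{cr}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\title[Free nilpotent groups and $A$-theory]{Automorphism groups of free nilpotent groups and Waldhausen's $A$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the stable integral homology of the automorphism groups of free nilpotent groups. As the nilpotency class grows it converges to the homology of Waldhausen's $A(*)$, and not to that of $Q_0(S^0)$, which by Galatius' theorem is the answer for free groups. A version with labels in a space $X$ gives $A(X)$, and computes stable cohomology with twisted coefficients.

We also compute the stable mod $p$ cohomology for free pro-$p$ groups, and show that the homotopy automorphisms of wedges of $2$-spheres already have the stable homology of $A(*)$.
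\end{abstract}
\maketitle

\section{Statement of results}

Let $N_n^c = F_n/\gamma_{c+1}F_n$ be the free nilpotent group of rank $n$ and class $c$. There are homomorphisms
$$\Aut(F_n) \lra \cdots \lra \Aut(N_n^3) \lra \Aut(N_n^2) \lra \Aut(N_n^1) = GL_n(\bZ).$$
On the right the stable homology is that of the $K$-theory of $\bZ$. On the left Galatius \cite{Galatius} has shown it to be that of $Q_0(S^0)$. Randal-Williams \cite{RW} extended this to graphs labelled by a space $X$, obtaining $Q_0(X_+)$, and from there computed the stable cohomology of $\Aut(F_n)$ with twisted coefficients.

For the groups in between, Szymik has proved homological stability \cite{Szymik1}, and has shown that their stable \emph{rational} homology is that of $GL_n(\bZ)$ \cite{Szymik2}. Bohmann and Szymik \cite{BS} have studied the associated tower of spectra $K(\Nil_c)$, where $\Omega^\infty K(\Nil_c) \simeq \bZ \times B\Aut(N^c_\infty)^+$. To our knowledge neither the integral stable homology for any $c \geq 2$, nor the limit of the tower, has been identified.

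We shall identify both. Write $F(K)$ for the free group on a pointed set $K$, the base point being the unit. The simplicial groups $F(S^m)/\gamma_{c+1}$ form a ring spectrum $\bS_c$ \cite{Schwede}, and these interpolate between the sphere spectrum $\bS$ and $\bS_1 = H\bZ$. Recall that $A(*) = K(\bS)$ is Waldhausen's algebraic $K$-theory of a point \cite{Waldhausen}. Throughout, ``for $n \gg 0$'' means for $n$ larger than a bound depending on the homological degree and on the other data, such as $c$.

\begin{MainThm}\label{thm:A}\mbox{}
\begin{enumerate}[(i)]
\item There are maps $B\Aut(N^c_n) \to BGL_n(\bS_c)$ which induce isomorphisms on $H_i(-;\bZ)$ for $n \gg 0$. Hence $K(\Nil_c) \simeq K(\bS_c)$.
\item If $c \geq 2^{i-1}$ then $H_i(\Aut(N_n^c);\bZ) \cong H_i(\Omega^\infty_0 A(*);\bZ)$ for $n \gg 0$. Furthermore
$$\holim_c K(\Nil_c) \simeq A(*).$$
\end{enumerate}
\end{MainThm}

Waldhausen has shown that the unit map splits, $A(*) \simeq \bS \vee \mathrm{Wh}^{\mathrm{Diff}}(*)$, and that $\Omega^{\infty+2}\mathrm{Wh}^{\mathrm{Diff}}(*)$ is the stable space of smooth pseudoisotopies of discs \cite{WJR}. This space therefore measures exactly the stable difference between automorphisms of free groups and of their nilpotent quotients.

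\begin{MainCor}\label{cor:B}
The cofibre of the map from the $K$-theory of free groups to $\holim_c K(\Nil_c)$ is $\mathrm{Wh}^{\mathrm{Diff}}(*)$. If $c \geq 2^{i-1}$ then $H_i(\Aut(F_n);\bZ) \to H_i(\Aut(N_n^c);\bZ)$ is split injective for $n \gg 0$.
\end{MainCor}
\begin{proof}
By Galatius' theorem we may replace $\Aut(F_n)$ by $\Sigma_n$. By construction this group maps to $GL_n(\bS_c)$ as permutation matrices, so the map in question is the unit $\bS \to A(*)$.
\end{proof}

\subsection{Labels and twisted coefficients}

Let $X$ be a simply-connected pointed space, and $\Lambda$ be a free simplicial group with $B\Lambda \simeq X$, for example its Kan loop group. Form the homotopy orbit space
$$\cG_n^c(X) := \Hom(N_n^c, \Lambda/\gamma_{c+1}\Lambda) \hq \Aut(N_n^c).$$
For $c=\infty$ this is the space of pointed graphs labelled by $X$ which appears in \cite{RW}. For finite $c$ the role of $Q(X_+)$ is taken by $A(X)$.

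\begin{MainThm}\label{thm:C}
For each $i$ and all sufficiently large $c$, independently of $X$, there is a natural isomorphism
$$\colim_n H_i(\cG_n^c(X);\bZ) \cong H_i(\Omega^\infty_0 A(X);\bZ).$$
\end{MainThm}

The method of \cite{RW} now applies. Let $H$ be the abelianisation of $N^c_n$. We write $S_\lambda$ for the Schur functor of a partition $\lambda$, $\lambda'$ for the conjugate partition, and $S^*$ for the free graded-commutative algebra.

\begin{MainCor}\label{cor:D}
Fix a range of degrees, let $c$ be sufficiently large, and let $n \gg 0$. In this range the following hold.
\begin{enumerate}[(i)]
\item $H_i(\Aut(N_n^c);H^*) \cong H_{i-1}(\Omega_0^\infty A(*);\bZ)$.
\item For a finite-dimensional $\bQ$-vector space $V$, the graded $GL(V)$-module $\bigoplus_\lambda H^*(\Aut(N_n^c);S_\lambda(H_\bQ)) \otimes S_{\lambda'}(V)[|\lambda|]$ is isomorphic to
$$H^*(GL_\infty(\bZ);\bQ) \otimes S^*\Big(\bigoplus_{k \geq 1}\bigoplus_{j=0}^{k-1} S_{(k-j,1^j)}(V)[2k-j]\Big).$$
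\end{enumerate}
\end{MainCor}

The generators with $j=0$ are those found for $\Aut(F_n)$ in \cite{RW}. Those with $j=k-1$ lie in $H^1(\Aut(N_n^c);\Sym^k(H_\bQ))$, as do Morita's traces \cite{Morita}. Part (ii) is close to Dotsenko's calculations for Lie algebras of derivations \cite{Dotsenko}, and we include it as an illustration.

\subsection{Free pro-$p$ groups}

Let $P_n^c$ be the quotient of $F_n$ by the $(c+1)$st term of its $p$-Zassenhaus filtration. It is a finite $p$-group, and $\lim_c \Aut(P_n^c)$ is the automorphism group of the free pro-$p$ group of rank $n$. Here the answer is entirely explicit.

\begin{MainThm}\label{thm:E}
The groups $H^i(\Aut(P_n^c);\bF_p)$ are independent of $n \gg 0$, and
$$\colim_c \lim_n H^*(\Aut(P_n^c);\bF_p) \cong H^*(\Omega_0^\infty(\bS \vee \Sigma\bC\bP^\infty_{-1});\bF_p).$$
For each $i$ there is a $c$ such that $H^i(\Aut(P_n^c);\bF_p) \to H^i(\Aut(F_n);\bF_p)$ is onto for $n \gg 0$.
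\end{MainThm}

The first summand is the spectrum of Galatius' theorem, and the second is the suspension of the spectrum of the Madsen--Weiss theorem. The order of the limits is part of the statement: our range for $n$ depends on $c$, and we claim nothing for fixed $n$ as $c \to \infty$.

\subsection{Wedges of spheres}

Waldhausen \cite{Waldhausen} describes $A(*)$ by means of the pointed homotopy automorphisms of $\vee^n S^d$, letting both $n$ and $d$ tend to infinity. It turns out that only the first suspension makes any difference.

\begin{MainThm}\label{thm:F}
For each $d \geq 2$ the map $B\hAut_*(\vee^n S^d) \to BGL_n(\bS)$ given by suspension induces an isomorphism on $H_i(-;\bZ)$ for $n \gg 0$. Hence
$$\bZ \times B\hAut_*(\vee^\infty S^d)^+ \simeq \Omega^\infty A(*).$$
\end{MainThm}

All these results come from Theorem \ref{thm:susp}, which says that suspending a free nilpotent group does not change the stable homology of its automorphisms. The group $\Aut(N^c_n)$ is built from $GL_n(\bZ)$ and the modules $\Hom(H,\Lie_j(H))$. Suspension changes $\Lie_j$ only by cross-effects, which have more covariant variables than there are contravariant ones to pair them with, and the stable homology of $GL_n(\bZ)$ cannot see such terms. After one suspension the lower central series converges, by a theorem of Curtis \cite{Curtis}.

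\section{An observation regarding twisted homology of general linear groups}

Let $R$ be $\bZ$ or $\bF_p$, let $\cP$ be the category of finitely generated free $R$-modules, and let $H=R^n$. A functor $\Phi$ on an additive category is \emph{reduced} if $\Phi(0)=0$. Its cross-effect $\cre_d\Phi(X_1,\ldots,X_d)$ is the natural summand of $\Phi(X_1 \oplus \cdots \oplus X_d)$ complementary to the images of the proper subsums, and $\Phi$ is \emph{polynomial of degree $\leq d$} if $\cre_{d+1}\Phi=0$. In this case $\cre_d\Phi$ is additive in each variable.

\begin{thm}[van der Kallen \cite{vdK}]\label{thm:vdK}
If $\Phi : \cP^{op} \times \cP \to \mathbf{Ab}$ is polynomial in each variable, then the stabilisation maps between the groups $H_i(GL_n(R);\Phi(H,H))$ are isomorphisms for $n \gg 0$.
\end{thm}

Call a sequence $M$ of $GL_n(R)$-modules \emph{stably acyclic} if for each $i$ we have $H_i(GL_n(R);M)=0$ for $n \gg 0$. The following is known: for $s=0$ it is due to Betley \cite{Betley}, and in general it follows from Scorichenko's theorem and Pirashvili's vanishing lemma \cite{FP}. We give a direct proof.

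\begin{prop}\label{prop:tensor}
Let $\Psi$ be a functor of $s$ contravariant and $t$ covariant variables in $\cP$, additive in each. If $t>s$ then $\Psi(H,\ldots,H)$ is stably acyclic.
\end{prop}
\begin{proof}
We have $\Psi(H,\ldots,H) = \Psi(R,\ldots,R) \otimes_R T(H)$ with $T(V) = (V^*)^{\otimes s} \otimes V^{\otimes t}$. By universal coefficients and Theorem \ref{thm:vdK}, it is enough to show that
\begin{equation}\label{eq:colim}
\colim_n H_i(GL_n(R);T(R^n))=0.
\end{equation}

We first show that the coinvariants $T(R^r)_{GL_r(R)}$ vanish for $r>s+t$. Let $\xi \otimes w$ be a standard basis tensor, with $\xi$ its contravariant part, and choose an index $k$ which does not occur in it. Let $e_j$ occur in $w$, and let $w'$ be obtained by replacing one such occurrence by $e_k$. The transvection $u : e_k \mapsto e_k+e_j$ sends $e_j^*$ to $e_j^*-e_k^*$, and gives the relation
\begin{equation}\label{eq:transv}
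u\xi \otimes w \equiv (\xi - u\xi) \otimes w'
\end{equation}
in the coinvariants. Thus a basis tensor which involves $e_j$ but not $e_j^*$ vanishes. Dually, so does one which involves $e_k^*$ but not $e_k$, so the left-hand side of \eqref{eq:transv} is always congruent to $\xi \otimes w$. If $e_j$ is repeated in $w$, then $w'$ has more distinct indices than $w$. We may therefore reduce to tensors with $t$ distinct covariant indices. As $t>s$ one of these is not a contravariant index, so the tensor vanishes.

Now suppose that \eqref{eq:colim} holds in degrees less than $i$, and let $x \in H_i(GL(V);T(V))$ with $V=R^n$. For $\tau \in T(R^r)$, the homomorphism $g \mapsto g \otimes 1$ and the map
$$- \otimes \tau : T(V) \lra T(V) \otimes T(R^r) = T(V \otimes R^r)$$
send $x$ to a class $x_\tau \in H_i(GL(V \otimes R^r);T(V \otimes R^r))$. This is additive in $\tau$. It is unchanged by the action of $GL_r(R)$ on $\tau$, because $1 \otimes GL_r(R)$ centralises $GL(V) \otimes 1$. Hence $x_\tau=0$.

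Let $GL(V) \times GL(V)$ act on $T(V)$ through the first factor, and let $\delta$ and $\iota$ be the diagonal and the inclusion of the first factor. The class $\delta_*x - \iota_*x$ is killed by projection to the first factor. By the K\"unneth theorem it lies in a summand built from the groups $H_j(GL(V);T(V))$ with $j<i$, so it dies on stabilising the first factor. Apply the homomorphism $(g,h) \mapsto g \oplus h^{\oplus(r-1)}$, which commutes with such stabilisation up to conjugation by a permutation matrix. It sends $\iota_*x$ to a stabilisation of $x$, and $\delta_*x$ to $x_\tau$ for $\tau = (e_1^*)^{\otimes s} \otimes e_1^{\otimes t}$. So $x$ vanishes in the colimit.
\end{proof}

We pass from additive to polynomial functors by a standard d\'evissage.

\begin{lem}\label{lem:devissage}
For $1 \leq j \leq k$ let $X_j$ be a sequence of objects with $GL_n(R)$-action in an additive category $\mathcal{C}_j$. Let $\Phi : \prod_j \mathcal{C}_j \to \mathbf{Ab}$ be reduced and of degree $\leq d_j$ in the $j$th variable. Suppose that $\Psi(X_1,\ldots,X_1,\ldots,X_k,\ldots,X_k)$ is stably acyclic whenever $\Psi$ is multiadditive and each $X_j$ occurs between $1$ and $d_j$ times. Then $\Phi(X_1,\ldots,X_k)$ is stably acyclic.
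\end{lem}
\begin{proof}
We induct on $\sum (d_j-1)$; if it is zero then $\Phi$ is multiadditive. Choose a variable with $d=d_j \geq 2$, suppress the others, and put $\Theta(X) = \cre_d\Phi(X,\ldots,X)$. The inductive hypothesis applies to $\cre_d\Phi$, so $\Theta(X_j)$ is stably acyclic.

The sum map gives a $\Sigma_d$-invariant map $\Theta \to \Phi$. Let $C$ be the cone of the resulting map $C_*(\Sigma_d;\Theta) \to \Phi$ from the bar complex. The functor $\cre_d$ is exact, and $\cre_d\Theta = \bZ[\Sigma_d] \otimes \cre_d\Phi$, so $\cre_d C$ is acyclic. The homology functors of $C$ are therefore reduced of degree $\leq d-1$, and give stably acyclic modules by induction. By the hyperhomology spectral sequences, both $C$ and $C_*(\Sigma_d;\Theta)$ have vanishing $GL_n(R)$-hyperhomology in each degree for $n \gg 0$. Hence so does $\Phi$.
\end{proof}

Let $\cS$ be the additive category of connected simplicial $R$-modules.

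\begin{defn}
A \emph{block} is a sequence of objects of $\cS$ with $GL_n(R)$-action of one of the forms
$$\Hom(H,L(H)), \qquad L(H), \qquad \Hom(H,D(H,\ldots,H)).$$
Here $L : \cP \to \cS$, and $D : \cP^k \to \cS$ with $k \geq 2$, are reduced and polynomial in each variable. Blocks of the last two forms are called \emph{positive}.

A coefficient system is \emph{admissible} if it has the form $\Phi(Z_1,\ldots,Z_k)$, where the $Z_j$ are blocks and $\Phi : \cS^k \to \mathbf{Ab}$ is polynomial in each variable. It is \emph{positive} if in addition $\Phi$ is reduced in some variable occupied by a positive block.
\end{defn}

\begin{prop}\label{prop:positive}
Positive coefficient systems are stably acyclic.
\end{prop}
\begin{proof}
The functor $\Phi$ is a finite sum of functors which in each variable are either constant or reduced. By Lemma \ref{lem:devissage} we may thus suppose that $\Phi$ is multiadditive and that at least one block is positive. Regard each occurrence of $H$ as a separate variable. We obtain a functor which is additive in $s$ contravariant variables, and reduced and polynomial in $t>s$ covariant variables. Applying Lemma \ref{lem:devissage} again preserves $s$ and does not decrease $t$, so Proposition \ref{prop:tensor} applies.
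\end{proof}

For an abelian group $M$, the functor $Z \mapsto H_q(Z;M)$ on $\cS$ is polynomial, as its $k$th cross-effect is the $q$th reduced homology of a smash product of $k$ connected spaces. It is reduced if $q>0$, and it is additive in $M$. So if $Z$ is a sum of blocks and $M$ is admissible, then $H_q(Z;M)$ is admissible. It is positive if $M$ is, or if $Z$ is a positive block and $q>0$.

\section{Towers of simplicial groups}

By the homology of a simplicial group we mean that of its classifying space.

\begin{defn}
A \emph{layer} is a sequence of simplicial $GL_n(R)$-modules
$$Y = \Hom(H,L(H)) \oplus L'(H),$$
where $L$ and $L'$ are reduced polynomial functors from $\cP$ to simplicial $R$-modules. A \emph{tower} is a sequence of simplicial groups over $GL_n(R)$, obtained from $GL_n(R)$ by finitely many extensions $1 \to Y \to G \to Q \to 1$ in which $Y$ is a layer and conjugation acts on it through $GL_n(R)$.

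A map of towers over $GL_n(R)$ is a \emph{stable equivalence} if for each $i$ and each admissible $M$ it induces an isomorphism on $H_i(-;M)$ for $n \gg 0$.
\end{defn}

The classifying space $BY$ of a layer is a sum of two blocks, and there is a Serre spectral sequence
\begin{equation}\label{eq:serre}
E^2_{i,j} = H_i(Q;H_j(BY;M)) \Longrightarrow H_{i+j}(G;M).
\end{equation}
Induction on the number of layers gives the following, from Proposition \ref{prop:positive} and Theorem \ref{thm:vdK} respectively. The second part is Szymik's argument \cite{Szymik1}.

\begin{lem}\label{lem:tower}
Let $G$ be a tower.
\begin{enumerate}[(i)]
\item If $M$ is positive then $H_i(G;M)=0$ for $n \gg 0$.
\item If $G$ has stabilisation maps compatible with its layers, then its homology with coefficients as in Theorem \ref{thm:vdK} stabilises. \qed
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:compare}
Let $Q$ and $Q'$ be towers.
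\begin{enumerate}[(i)]
\item If $Q \to Q'$ is a stable equivalence and $G'$ is an extension of $Q'$ by a layer, then $G' \times_{Q'} Q \to G'$ is a stable equivalence.
\item Let $G \subset G'$ be extensions of $Q$ by layers $Y \subset Y'$. If $Y'/Y$ is a positive block, or if $Y' = Y \oplus L(H)$ with $L$ reduced and polynomial, then $G \to G'$ is a stable equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
In (i) the map of spectral sequences \eqref{eq:serre} is an isomorphism on each $E^2_{i,j}$ for $n \gg 0$. The same holds in the second case of (ii), by Lemma \ref{lem:tower} (i), because $H_j(BY;M) \to H_j(BY';M)$ is split injective with positive cokernel.

In the first case of (ii), the fibre of $BG \to BG'$ is $G'/G = Y'/Y =: Z$. As $Z$ is connected, $\pi_0 G \to \pi_0 G'$ is onto. The group $G$ acts on $Z$ by conjugation, so the monodromy on $H_j(Z;M)$ is the action through $GL_n(R)$. For $j>0$ this coefficient system is positive. Thus each term off the bottom row of the Serre spectral sequence vanishes for $n \gg 0$.
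\end{proof}

\section{Suspending a free nilpotent group}

We write $\gamma_j$ for the lower central series if $R=\bZ$, and for the Zassenhaus filtration if $R=\bF_p$, and put $\gamma_\infty=1$. For a free group $F$ there is a natural isomorphism $\gamma_jF/\gamma_{j+1}F \cong \Lie_j(H_1(F;R))$, where $\Lie_j$ is the degree $j$ part of the free Lie ring, or of the free restricted Lie algebra. This is a reduced polynomial functor. An endomorphism of $F/\gamma_{c+1}F$, with $c$ finite, which is invertible on $H_1(-;R)$ is invertible on each of these quotients, so is an automorphism.

Fix a finitely generated free group $\Lambda$, which will be trivial except in Section \ref{sec:labels}. Put $\Pi = \Lambda/\gamma_{c+1}\Lambda$ and $U = H_1(\Lambda;R)$. For a pointed set $K$ and $1 \leq c \leq \infty$, let
$$E^c(K) := \ker\big((\Lambda * F(K))/\gamma_{c+1} \lra \Pi\big).$$
A pointed map $K \to E^c(K')$ is the same as a homomorphism $(\Lambda * F(K))/\gamma_{c+1} \to (\Lambda * F(K'))/\gamma_{c+1}$ under and over $\Pi$, so $E^c$ is a monad. We have $E^1(K) = \widetilde{R}[K]$, and for $2 \leq c < \infty$ there are central extensions
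\begin{equation}\label{eq:central}
1 \lra L_c(\widetilde{R}[K]) \lra E^c(K) \lra E^{c-1}(K) \lra 1,
\end{equation}
where $L_c(W) := \ker(\Lie_c(U \oplus W) \to \Lie_c(U))$ is reduced and polynomial.

We apply such functors to simplicial objects degreewise. Let $S^m$ be the $m$th smash power of $S^1 = \Delta^1/\partial\Delta^1$, let $K_m = \vee^n S^m$, and consider the simplicial monoid
$$\End_n^c(m) := \map_*(K_m, E^c(K_m)).$$
A $k$-simplex is a natural family, indexed by the maps $[j] \to [k]$, of endomorphisms of the groups $(\Lambda * F((K_m)_j))/\gamma_{c+1}$ under and over $\Pi$. The group for $K_m \wedge S^1$ is degreewise a coproduct under $\Pi$ of copies of the group for $K_m$. Acting on each copy defines the \emph{suspension} homomorphism $\End^c_n(m) \to \End^c_n(m+1)$. We denote the colimit by $m=\infty$.

The inclusion $M_n(R) \to \End_n^1(m)$, $g \mapsto g \otimes 1$, is a weak equivalence. Let $\widehat{G}_n^c(m) \subset \End^c_n(m)$ be the union of the components which lie over $GL_n(R)$, and $G^c_n(m) \subset \widehat{G}_n^c(m)$ be the strict preimage of $GL_n(R)$. This inclusion is a weak equivalence, as $\End_n^c(m) \to \End^1_n(m)$ is a Kan fibration. When $\Lambda$ is trivial and $c$ is finite, $G_n^c(0)$ is $\Aut(N_n^c)$ or $\Aut(P_n^c)$.

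For $W \in \cP$ and a reduced polynomial functor $L$ from $\cP$ to $R$-modules, put
$$W_m := W \otimes \widetilde{\bZ}[S^m], \qquad L^m(W) := \map_*(S^m, L(W_m)).$$
The simplicial module $W_m$ is homotopy equivalent to one which vanishes in degrees less than $m$, and functors applied degreewise preserve homotopies. By the Eilenberg--Zilber theorem it follows, as in \cite{DP}, that
\begin{equation}\label{eq:conn}
\cre_kL(W^1_m,\ldots,W^k_m) \text{ is $(km-1)$-connected.}
\end{equation}

\begin{lem}\label{lem:istower}
For finite $c$ the $G^c_n(m)$ form a tower. We have $G^1_n(m) = GL_n(R)$, and for $c \geq 2$ there are extensions
$$1 \lra \Hom(H,L_c^m(H)) \lra G_n^c(m) \lra G_n^{c-1}(m) \lra 1.$$
\end{lem}
\begin{proof}
The endomorphisms making up a simplex of $G^c_n(m)$ are invertible on $H_1(-;R)$, so are automorphisms. Thus $G^c_n(m)$ is a simplicial group. By \eqref{eq:central} the map $\End_n^c(m) \to \End_n^{c-1}(m)$ is a Kan fibration. By \eqref{eq:conn} with $k=1$ it is onto on $\pi_0$, so it is onto.

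The kernel consists of the families of automorphisms $x \mapsto x \cdot \alpha(x)$, where $\alpha$ is a linear map from $H_m$ to $L_c(H_m)$, extended by zero on $U$. Composition corresponds to adding the $\alpha$, and conjugation acts on $\alpha$ through the action on $H_1(-;R)$.
\end{proof}

On layers, suspension is induced by the map $L^m \to L^{m+1}$ which comes from the assembly map $L(W_m) \wedge S^1 \to L(W_{m+1})$.

\begin{lem}\label{lem:filtration}
There is a finite filtration $J_1 \subset J_2 \subset \cdots \subset L^{m+1}$ by reduced polynomial functors such that
\begin{enumerate}[(i)]
\item suspension factors through a weak equivalence $L^m \to J_1$;
\item for $k \geq 2$ we have $(J_k/J_{k-1})(W) = D_k(W,\ldots,W)$, where $D_k$ is reduced and polynomial in each of $k$ variables, and has $m$-connected values.
\end{enumerate}
\end{lem}
\begin{proof}
The simplicial module $L(W_{m+1})$ is the diagonal of $[k] \mapsto L(W_m^{\oplus k})$, whose normalised chains in degree $k$ are $\cre_kL(W_m,\ldots,W_m)$. The skeleta in this direction give a finite filtration $I_k$ of $L(W_{m+1})$ with $I_0=0$ and
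$$I_k/I_{k-1} = \cre_kL(W_m,\ldots,W_m) \otimes \widetilde{\bZ}[\Delta^k/\partial\Delta^k].$$
Put $J_k = \map_*(S^{m+1},I_k)$. The assembly map factors through $I_1 = L(W_m) \otimes \widetilde{\bZ}[S^1]$, which gives (i). For $k \geq 2$ the module $I_k/I_{k-1}$ is $(2m+1)$-connected by \eqref{eq:conn}. Thus $\map_*(S^{m+1},I_k/I_{k-1})$ is $m$-connected, and $J_k$ surjects onto it with kernel $J_{k-1}$. This gives (ii).
\end{proof}

In particular $L^m \to L^{m+1}$ is $m$-connected. By \eqref{eq:central} so is $\End_n^c(m) \to \End^c_n(m+1)$, for all $n$ and all finite $c$.

\begin{thm}\label{thm:susp}
For finite $c$ and each $m \geq 0$, the map $G_n^c(m) \to G_n^c(m+1)$ is a stable equivalence. Hence $G^c_n(m) \to G_n^c(\infty)$ induces an isomorphism on $H_i(-;\bZ)$ for $n \gg 0$.
\end{thm}
\begin{proof}
We induct on $c$, the case $c=1$ being trivial. Put $Q = G_n^{c-1}(m)$, and factor the map as
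$$G^c_n(m) \lra P := G_n^c(m+1) \times_{G_n^{c-1}(m+1)} Q \lra G_n^c(m+1).$$
The second map is a stable equivalence by induction and Lemma \ref{lem:compare} (i).

Apply Lemma \ref{lem:filtration} to $L_c$, and put $Y_k = \Hom(H,J_k(H))$. This is a normal subgroup of $P$. Let $P_k \subset P$ be its product with the image of $G_n^c(m)$, which is an extension of $Q$ by the layer $Y_k$. Then $G^c_n(m) \to P_1$ is a weak equivalence, and $P_k=P$ for large $k$. For $k \geq 2$ the quotient $Y_k/Y_{k-1} = \Hom(H,D_k(H,\ldots,H))$ is a positive block, so $P_{k-1} \to P_k$ is a stable equivalence by Lemma \ref{lem:compare} (ii).

For the last claim, all suspensions with $m>i$ induce isomorphisms on $H_i$ for every $n$, so only finitely many need be considered.
\end{proof}

\section{Proof of the main theorems}

In this section $R=\bZ$, and we write $\ell = \lceil \log_2(c+1) \rceil$.

\subsection{Recollections on simplicial groups}\label{sec:recall}

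Schwede \cite{Schwede} associates a connective ring spectrum to a pointed algebraic theory. Its underlying spectrum is obtained by evaluating the free algebra monad on spheres, and its modules are the spectra of algebras for the theory. For the monad $E^c$ with $\Lambda$ trivial this is $\bS_c$, and $\End_n^c(\infty)$ is the endomorphism monoid of the free $\bS_c$-module of rank $n$.

By Kan and Milnor, simplicial groups model connected pointed spaces, with $F(K)$ corresponding to $\Sigma K$. So for $m \geq 1$ we have
$$\widehat{G}_n^\infty(m) \simeq \hAut_*(\vee^n S^{m+1}),$$
compatibly with suspension, and $\widehat{G}_n^\infty(\infty) \simeq GL_n(\bS)$.

\begin{thm}[Curtis \cite{Curtis}]\label{thm:Curtis}
If $F$ is an $(m-1)$-connected free simplicial group, with $m \geq 1$, then $\gamma_{c+1}F$ is $(m-1+\ell)$-connected.
\end{thm}

For $\Lambda$ trivial and $m \geq 1$, the fibre $\map_*(K_m,\gamma_{c+1}F(K_m))$ of $\End_n^\infty(m) \to \End^c_n(m)$ is therefore $(\ell-1)$-connected. In particular $\pi_0\bS_c=\bZ$, so $\widehat{G}_n^c(\infty) \simeq GL_n(\bS_c)$. Moreover, for all $n$ and all $1 \leq m \leq \infty$,
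\begin{equation}\label{eq:curtis}
B\widehat{G}_n^\infty(m) \lra B\widehat{G}_n^c(m) \text{ is $(\ell+1)$-connected.}
\end{equation}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:F}}

The first claim of Theorem \ref{thm:A} (i) is Theorem \ref{thm:susp} with $m=0$. Suspension preserves coproducts, so it induces a map of spectra $K(\Nil_c) \to K(\bS_c)$, compatible as $c$ varies. By the group-completion theorem \cite{MS} this is a homology equivalence of infinite loop spaces, so is an equivalence. By \eqref{eq:curtis} with $m=\infty$ the map $A(*) \to K(\bS_c)$ is $(\ell+1)$-connected. As $i \leq \ell$ precisely when $c \geq 2^{i-1}$, part (ii) follows.

For Theorem \ref{thm:F} put $m=d-1$. Given $i$, choose $c \geq 2^{i-1}$. By \eqref{eq:curtis} the map $B\widehat{G}_n^\infty(m) \to B\widehat{G}^\infty_n(\infty)$ is identified on $H_i$ with $B\widehat{G}_n^c(m) \to B\widehat{G}^c_n(\infty)$, and Theorem \ref{thm:susp} applies. The plus-constructions are $H$-spaces under wedge sum, so a homology equivalence between them is an equivalence. \qed

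\subsection{Proof of Theorem \ref{thm:C}}\label{sec:labels}

To begin with let $\Lambda$ be discrete, of finite rank $a$, and let $*$ denote the coproduct of nilpotent groups of class $\leq c$. Then $G_n^c(0)$ is the group of automorphisms of $\Pi * N_n^c$ under and over $\Pi$. Let $O_n^c$ be the larger group of automorphisms over $\Pi$.

\begin{lem}\label{lem:section}
The $O_n^c$ form a tower, and $G_n^c(0) \to O_n^c$ is a stable equivalence.
\end{lem}
\begin{proof}
We have $O_n^1 = \Hom(U,H) \rtimes GL_n(\bZ)$. As in Lemma \ref{lem:istower}, for $c \geq 2$ the map $O_n^c \to O_n^{c-1}$ is onto with kernel $\Hom(U \oplus H,L_c(H))$, on which conjugation acts through $O^1_n$. Write $L_c = \bigoplus_{k \geq 1} L_{c,k}$ according to the degree in $H$, and grade the kernel by the summands
$$\Hom(H,L_{c,k+1}(H)) \oplus \Hom(U,L_{c,k}(H)), \qquad k \geq 0,$$
where $L_{c,0}=0$. The subgroup $\Hom(U,H)$ preserves the associated decreasing filtration and acts trivially on its quotients. So these summands are the layers of a tower. The induced layers of $G^c_n(0)$ are the first terms, and the second terms are reduced polynomial functors of $H$. Apply parts (i) and (ii) of Lemma \ref{lem:compare}, one layer at a time.
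\end{proof}

Let $\cM$ be the groupoid of finitely generated free nilpotent groups $N$ of class $c$ with a homomorphism $f : N \to \Pi$. Let $\cR$ be the groupoid of groups under and over $\Pi$ which are isomorphic to some $(\Pi * N_n^c, \mathrm{id} * 1)$. Both are symmetric monoidal under coproduct, and there is a symmetric monoidal functor
$$\iota : \cM \lra \cR, \qquad (N,f) \longmapsto (\Pi * N, \mathrm{id} * f).$$
Indeed for $N=N_n^c$ the substitution $x_j \mapsto x_j f(x_j)^{-1}$ on the standard generators identifies the standard object with $\iota(N,f)$. This substitution is natural in $\Lambda$ and compatible with block sum, so $\iota$ is modelled by a natural map of topological monoids
\begin{equation}\label{eq:monoids}
\coprod_{n \geq 0} \Hom(N_n^c,\Pi) \hq \Aut(N_n^c) \lra \coprod_{n \geq 0} BG_n^c(0).
\end{equation}

\begin{lem}\label{lem:gc}
The map \eqref{eq:monoids} induces an equivalence on group-completions.
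\end{lem}
\begin{proof}
Let $z = (\Pi,\mathrm{id}) * (\bZ,1) \in \cM$. As $(\Pi,\mathrm{id}) * (N,f) \cong (\Pi,\mathrm{id}) * (N,1)$, inverting $z$ inverts all of $\pi_0\cM$. Inverting $\iota(z)$ likewise inverts all of $\pi_0\cR$.

The forgetful functor $u : \cR \to \cM$ is a map of $\cM$-modules. It is injective on $\pi_0$, multiplication by $z$ takes every component of $\cM$ to one which is hit by $u$, and on such components $u$ is the inclusion $G_n^c(0) \to O_n^c$. Multiplication by $z$ increases $n$, so by Lemma \ref{lem:section} the map
$$u_* : H_*(B\cR)[z^{-1}] \lra H_*(B\cM)[z^{-1}]$$
is an isomorphism. The composition $u\iota$ is multiplication by $(\Pi,\mathrm{id})$, which is invertible after localisation. Hence $\iota$ is an isomorphism on localised homology, and the group-completion theorem applies.
\end{proof}

By Theorem \ref{thm:susp} we may replace $G_n^c(0)$ by $\widehat{G}_n^c(\infty)$ in Lemma \ref{lem:gc}. All the constructions are functorial in $\Lambda$ and commute with filtered colimits, so the conclusion holds for free groups of any rank.

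Now let $\Lambda$ be a connected free simplicial group, apply this in each simplicial degree, and realise. Group-completion commutes with realisation. The source of \eqref{eq:monoids} realises to $\coprod_n \cG_n^c(X)$, and each $\cG_n^c(X)$ is connected. Writing $\widehat{G}_n^c(\Lambda;m)$ for the realisation of the monoids $\widehat{G}_n^c(m)$, we obtain a natural isomorphism
\begin{equation}\label{eq:labelled}
\colim_n H_*(\cG_n^c(X)) \cong \colim_n H_*(B\widehat{G}_n^c(\Lambda;\infty)).
\end{equation}

It remains to let $c$ grow. The simplicial groups $E^c(K_m)$ are $(m-1)$-connected in each degree of $\Lambda$, so $\map_*(K_m,-)$ commutes with their realisation. For $c=\infty$ we have $E^\infty(K_m) = F(\Lambda_+ \wedge K_m) \simeq \Omega\Sigma(\Lambda_+ \wedge K_m)$. By Freudenthal's theorem the suspension maps are then $m$-connected, just as for finite $c$, and $\widehat{G}_n^\infty(\Lambda;\infty) \simeq GL_n(\bS[\Lambda])$. These are the monoids which define $A(X)$ \cite{Waldhausen}.

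The kernel of $E^\infty(K_m) \to E^c(K_m)$ is the kernel of the split surjection
$$\gamma_{c+1}(\Lambda * F(K_m)) \lra \gamma_{c+1}\Lambda,$$
so for $m \geq 1$ it is $\ell$-connected by Theorem \ref{thm:Curtis}. Hence $\widehat{G}^\infty_n(\Lambda;m) \to \widehat{G}_n^c(\Lambda;m)$ is $(\ell-m)$-connected. Taking $m = \lfloor \ell/2 \rfloor$ shows that the connectivity of $GL_n(\bS[\Lambda]) \to \widehat{G}_n^c(\Lambda;\infty)$ tends to infinity with $c$, uniformly in $n$ and $X$. Together with \eqref{eq:labelled} this proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:D}}

We use the fibration $\Pi^n \to \cG_n^c(X) \to B\Aut(N_n^c)$, as in \cite{RW}. By Theorem \ref{thm:Curtis} the map $\Lambda \to \Pi$ is as highly connected as we like, and by Lemma \ref{lem:tower} (ii) we may work in the limit $n \to \infty$.

For (i) take $X=S^{k+1}$, with $k$ much larger than $i$. In degrees less than $2k$ the reduced homology of $\Pi^n$ is $H^*$, in degree $k$. Thus
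$$H_i(\Aut(N_\infty^c);H^*) \cong H_{i+k}(\Omega_0^\infty A(S^{k+1}),\Omega_0^\infty A(*)).$$
By Waldhausen's calculation of the stabilisation of $A$-theory \cite{WaldStab}, the spectrum $A(S^{k+1})$ agrees with $A(*) \vee \Sigma^\infty S^{k+1}$ in these degrees. The claim follows from the K\"unneth theorem.

For (ii) take $X = K(V^*,2)$. In our range the spectral sequence has
$$E_2^{i,j} = H^i(\Aut(N_n^c);\wedge^j(H_\bQ \otimes V)) = \bigoplus_{|\lambda|=j} H^i(\Aut(N_n^c);S_\lambda(H_\bQ)) \otimes S_{\lambda'}(V).$$
The scalars in $GL(V)$ act on different rows with different weights, so it collapses and the filtration splits. By Goodwillie's theorem \cite{Goodwillie}, the reduced rational homotopy of $A(X)$ is the reduced cyclic homology of $C_*(\Omega X;\bQ) \simeq S^*(V^*[1])$, shifted up by one. This cyclic homology is the quotient of the positive weight part of the de Rham complex $S^*(V^*[1] \oplus V^*[2])$ by the exact forms. In weight $k$ it consists of the $S_{(k-j,1^j)}(V^*)$ in degree $2k-j-1$, for $0 \leq j<k$. Finally $A(*) \to K(\bZ)$ is a rational equivalence, and the rational cohomology of a connected infinite loop space is freely generated by the dual of its homotopy. \qed

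\section{Torsion calculations}

We now take $R=\bF_p$ and $\Lambda$ trivial, and write $\bS_{c,p}$ for the ring spectrum of the monad $E^c$. Its homotopy groups are finite $p$-groups. As $G^c_1(m)$ is a group, every element of $\pi_0\bS_{c,p}$ lying over $1 \in \bF_p$ is a unit. So $\pi_0\bS_{c,p} \to \bF_p$ has nilpotent kernel, and $\widehat{G}_n^c(\infty) \simeq GL_n(\bS_{c,p})$. Topological cyclic homology will always be $p$-completed.

\begin{lem}\label{lem:TC}
The map $TC(\bS) \to \holim_c TC(\bS_{c,p})$ is an equivalence.
\end{lem}
\begin{proof}
By Rector \cite{Rector} and Bousfield--Kan \cite{BK}, for $m \geq 1$ we have
$$\pi_*F(S^m) \otimes \bZ_p \cong \lim_c \pi_*(F(S^m)/\gamma_{c+1}).$$
The suspension maps are $m$-connected for every $c$, so $\bS \to \holim_c \bS_{c,p}$ is the $p$-completion.

Smashing with a connective spectrum of finite type commutes with limits of towers of connective spectra. Thus $\lim_c H_*(\bS_{c,p};\bF_p) = \bF_p$, and the groups in this tower are finite in each degree. Limits of towers of finite groups are exact, so the skeletal spectral sequence of the cyclic bar construction gives $\lim_c H_*(THH(\bS_{c,p});\bF_p) = \bF_p$. Hence $THH(\bS) \to \holim_c THH(\bS_{c,p})$ is a $p$-adic equivalence.

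Homotopy fixed points commute with limits. So do homotopy orbits for the circle, on towers of connective spectra. The claim now follows from the description \cite{NS} of $TC$ as the fibre of a map $THH^{hS^1} \to THH^{tS^1}$, after $p$-completion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Stability is Lemma \ref{lem:tower} (ii). By Theorem \ref{thm:susp} the stable homology of $\Aut(P_n^c)$ is that of $\Omega^\infty_0 K(\bS_{c,p})$. It is finite in each positive degree, so this space has finite homotopy groups. Let $\mathcal{K}_c$ be its $p$-completion.

By the theorem of Dundas--Goodwillie--McCarthy \cite{DGM}, the map $\bS_{c,p} \to H\bF_p$ has the same $p$-completed relative term in $K$-theory as in $TC$. The trace $K(\bF_p)^\wedge_p \to TC(\bF_p)$ is an isomorphism on homotopy groups in non-negative degrees \cite{HM}. Therefore $\mathcal{K}_c \simeq \Omega_0^\infty TC(\bS_{c,p})$. B\"okstedt--Hsiang--Madsen \cite{BHM} have shown that $TC(\bS)$ is the $p$-completion of $\bS \vee \Sigma\bC\bP^\infty_{-1}$. Put $\mathcal{K} = \Omega_0^\infty(\bS \vee \Sigma\bC\bP^\infty_{-1})$. By Lemma \ref{lem:TC} there is a map from $\mathcal{K}$ to the tower $\{\mathcal{K}_c\}$, and $\pi_i\mathcal{K} \otimes \bZ_p \cong \lim_c \pi_i\mathcal{K}_c$.

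The groups $\pi_i\mathcal{K}$ are finitely generated and the $\pi_i\mathcal{K}_c$ are finite, so $\{\pi_i\mathcal{K}_c\}_c$ is pro-isomorphic to $\{\pi_i\mathcal{K}/p^k\}_k$. For a finitely generated abelian group $\pi$ we have
$$\colim_k H^*(K(\pi/p^k,i);\bF_p) \cong H^*(K(\pi,i);\bF_p).$$
Induction over Postnikov towers then gives $\colim_c H^*(\mathcal{K}_c;\bF_p) \cong H^*(\mathcal{K};\bF_p)$, as required.

Finally, the maps $\Sigma_n \to \Aut(P^c_n)$ induce the unit $\bS \to TC(\bS_{c,p})$. This factors through the unit of $TC(\bS)$, which is $p$-adically split by $TC(\bS) \to THH(\bS)^\wedge_p$. So $H^i(\mathcal{K};\bF_p) \to H^i(Q_0(S^0);\bF_p)$ is onto. The target is finite, so it is hit by $H^i(\mathcal{K}_c;\bF_p)$ for some $c$. By Galatius' theorem it is $H^i(\Aut(F_n);\bF_p)$ for $n \gg 0$.
\end{proof}

\end{document}
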